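\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}

\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Class groups of unbounded rank in prime degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

For a prime $\ell$, the $\ell$-rank $\rk_\ell\Cl(K)$ of the class group of a number field $K$ is the dimension of $\Cl(K)/\ell\Cl(K)$ over $\F_\ell$. A folklore conjecture asserts that, for every $\ell$ and every $d>1$, this rank is unbounded as $K$ runs over the fields of degree $d$. See \cite[Conjecture 1.2]{BG} for a more general formulation and \cite{GL1} for a survey. If the conjecture holds in degree $d$, then it holds in every degree divisible by $d$, so the essential case is that of prime $d$.

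When $d=\ell$ the conjecture follows from genus theory, by work of Gauss for $\ell=2$ and of Brumer and Rosen in general (see \cite{Brumer,GL1}). When $d\neq\ell$, the known constructions give only a fixed rank for each pair $(\ell,d)$. Nakano \cite{Nakano} obtained rank $\lfloor d/2\rfloor+1$, and rank $d$ for $\ell=2$. Levin \cite{Levin} obtained roughly $d/2+d/(\ell-1)$ for large $d$, and Gillibert and Levin \cite{GL2} found infinitely many cubic fields of $2$-rank at least $11$. As is pointed out in \cite{BG,GL1,GL2}, the conjecture has been open for every pair with $\ell\nmid d$, whether or not $d$ is prime.

In this paper we prove it for certain pairs of distinct primes.

\begin{theorem}\label{T:1}
Let $\ell$ be an odd prime, and suppose that $d=(\ell^n-1)/(\ell-1)$ is prime for some $n\geq 5$. If $\ell\equiv 23\pmod{24}$, suppose also that $n\geq 2\ell+3$. Then $\rk_\ell\Cl(K)$ is unbounded as $K$ runs over the number fields of degree $d$.
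\end{theorem}

\begin{corollary}
The conjecture holds when $(\ell,d)$ is one of
\[
(3,1093),\quad (5,19531),\quad (7,2801),\quad (13,30941),\quad (17,88741).
\]
\end{corollary}

The prime $2$ requires a different construction.

\begin{theorem}\label{T:2}
Let $d=2^n-1$ be a Mersenne prime with $n\equiv 1\pmod{12}$ and $n>13$, for example $d=2^{61}-1$. Then $\rk_2\Cl(K)$ is unbounded as $K$ runs over the number fields of degree $d$.
\end{theorem}

Both results can be made quantitative.

\begin{theorem}\label{T:3}
Let $(\ell,d)$ be as in Theorem~\ref{T:1} or Theorem~\ref{T:2}. There are constants $\kappa,\delta>0$ such that infinitely many fields $K$ of degree $d$ satisfy
\[
\rk_\ell\Cl(K)\geq \kappa\,\frac{\log|\Disc(K)|}{\log\log|\Disc(K)|},
\]
and such that, for each $r$ and all large $X$, there are $\gg_r X^\delta$ fields of degree $d$ with $|\Disc(K)|\leq X$ and $\rk_\ell\Cl(K)\geq r$.
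\end{theorem}

Brumer and Silverman \cite{BS} asked whether the $\ell$-rank in a fixed degree is always $O(\log|\Disc(K)|/\log\log|\Disc(K)|)$. If so, the first bound is sharp up to the constant. We also obtain the conjecture over any base field.

\begin{theorem}\label{T:4}
Let $(\ell,d)$ be as in Theorem~\ref{T:1} or Theorem~\ref{T:2}, let $k$ be a number field, and let $d'$ be a multiple of $d$. Then the $\ell$-rank of the class group is unbounded among the extensions of $k$ of degree $d'$.
\end{theorem}

Our fields have Galois group $\SL_n(\ell)$, acting on the $d$ points of projective space. They have no proper subfields other than $\Q$, and their permutation character is the sum of the trivial character and an irreducible one. Modulo $\ell$, however, the permutation module has further submodules, consisting of polynomial functions of low degree. We show that a cohomology class with values in such a submodule can be ramified at $p$ and yet become unramified in the full permutation module. Each prime at which this happens contributes to the class group, just as a ramified prime does in the theory of Gauss.

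The method is confined to degrees of a special shape (Remark~\ref{R:limit}) and says nothing about quadratic or cubic fields. It is expected, but not known, that every $\ell$ admits a prime $d$ as in our theorems.

\section{Constructing fields with specified decomposition groups}

Throughout, $\ell$, $n$ and $d$ are as in Theorem~\ref{T:1} or Theorem~\ref{T:2}, and we put $V=\F_\ell^n$ and $G=\SL_n(\ell)$. Since $d$ is prime, $n$ is prime and $n\nmid\ell-1$. Hence $G$ is simple and $\GL_n(\ell)=\F_\ell^\times\times G$.

We call a unipotent element of $G$ \emph{special} if it has at least two Jordan blocks of size $2$ (for $\ell$ odd), or at least two of size $3$ (for $\ell=2$). Our aim in this section is to construct $G$-extensions of $\Q$ in which many primes have decomposition group generated by a special element.

We use the rigidity criterion of Belyi, Fried, Matzat and Thompson in the following form; see \cite[Chapter 3]{Volklein} or \cite[Chapter 8]{Serre}.

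\begin{theorem}\label{T:rigid}
Let $g_1,\dots,g_r$ be generators with product $1$ of a finite group $\Gamma$ with trivial centre, and let $C_i$ be the conjugacy class of $g_i$. Suppose that the tuple is
\begin{itemize}
\item \emph{rigid:} every generating tuple in $C_1\times\dots\times C_r$ with product $1$ is conjugate to it;
\item \emph{rational:} for each $m$ prime to $|\Gamma|$, the list $C_1^m,\dots,C_r^m$ is a permutation of $C_1,\dots,C_r$.
\end{itemize}
Then there is a regular Galois extension of $\Q(T)$ with group $\Gamma$ and $r$ branch points, whose inertia groups are generated by elements of $C_1,\dots,C_r$.
\end{theorem}

To recognize generating sets we appeal to known results on maximal subgroups.

\begin{lemma}\label{L:gen}
Let $H\subset G$ be an irreducible subgroup which contains
\begin{enumerate}
\item[(i)] a special element;
\item[(ii)] an element not conjugate over $\overline{\F}_\ell$ to any scalar multiple of its inverse;
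\item[(iii)] a nonscalar element with an eigenspace of codimension at most $\max(2,\sqrt n/2)$.
\end{enumerate}
Then $H=G$.
\end{lemma}

\begin{proof}
Otherwise $H$ lies in an irreducible maximal subgroup $H'$. As $n$ is an odd prime not dividing $\ell-1$, and $\F_\ell$ is a prime field, Aschbacher's theorem \cite{Asch} leaves three possibilities.

First, $H'$ may permute $n$ independent lines in $V\otimes\overline{\F}_\ell$. Its unipotent elements are then conjugate to permutation matrices, so the sizes of their Jordan blocks are powers of $\ell$. This contradicts (i). Second, $H'$ may preserve a nondegenerate bilinear form up to scalars, which contradicts (ii).

Third, $H'$ may lie in Aschbacher's class $\mathcal S$ of absolutely irreducible almost simple subgroups. For $n=5$ and $n=7$ these are listed in \cite[Tables 8.19 and 8.36]{BHR}. If $n=5$, then $H'$ is $\mathrm{PSL}_2(11)$, $M_{11}$ or $\mathrm{PSU}_4(2)$, and $\ell\notin\{2,3,5,11\}$ by our hypotheses. If $n=7$, then $H'=\mathrm{PSU}_3(3)$ and $\ell\equiv1\pmod 4$. In each case $\ell\nmid|H'|$, contradicting (i).

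For $n>10$, Guralnick and Saxl \cite[Theorem 7.1]{GS} prove that every eigenspace of every nonscalar element of a group in $\mathcal S$ has codimension greater than $\max(2,\sqrt n/2)$, unless the socle is an alternating group and $V$ is its fully deleted permutation module. The first alternative contradicts (iii). The second contradicts (ii), because that module is self-dual.
\end{proof}

We will build rigid tuples from matrices of rational functions. A \emph{system} of size $c$ over $\F_\ell$ consists of a finite-dimensional space $U$, an element $x\in\GL(U)$, and linear maps $P:\F_\ell^c\to U$ and $Q:U\to\F_\ell^c$ such that $y=1+PQ$ is invertible. Its \emph{transfer matrix} is
\[
R(z)=1+Qx(x-z)^{-1}P,
\]
so that $R(\infty)=1$ and $R(0)=1+QP$. The system is \emph{minimal} if no proper $x$-stable subspace contains $\im P$ and no nonzero $x$-stable subspace lies in $\ker Q$.

Let $\phi\in\F_\ell[z]$ be monic and irreducible. Over the local ring at $\phi$, a matrix $R\in\GL_c(\F_\ell(z))$ has a Smith normal form $\diag(\phi^{e_1},\dots,\phi^{e_c})$. We call the integers $e_i$ the \emph{exponents} of $R$ at $\phi$. The next lemma is Kalman's realization theorem \cite[Chapter 10]{KFA}, and we recall its proof.

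\begin{lemma}\label{L:kalman}
Let $R\in\GL_c(\F_\ell(z))$, with $R(\infty)=1$ and with $R(0)$ defined and invertible. Then $R$ is the transfer matrix of a minimal system, which is unique up to isomorphism. The elementary divisors of $x$ are the $\phi^{-e}$ for the negative exponents $e$, and those of $yx$ are the $\phi^{e}$ for the positive exponents $e$.
\end{lemma}

\begin{proof}
Given a minimal system, let $z$ act on $U$ by $x$. The map $\F_\ell[z]^c\to\F_\ell(z)^c/\F_\ell[z]^c$ induced by $R$ is the composite of the surjection $\sum w_iz^i\mapsto\sum x^iPw_i$ onto $U$ and the injection $v\mapsto Qx(x-z)^{-1}v$. Hence
\[
U\cong (R\,\F_\ell[z]^c+\F_\ell[z]^c)/\F_\ell[z]^c
\]
as $\F_\ell[z]$-modules. Under this isomorphism $Pw$ is the class of $Rw$, and $-Qxv$ is the coefficient of $z^{-1}$ in the expansion of $v$ at infinity. Conversely, these formulas define a minimal system with transfer matrix $R$. This gives existence, uniqueness and the elementary divisors of $x$. For $yx$, note that $R^{-1}$ is the transfer matrix of the minimal system $(U,yx,P,-Qy^{-1})$.
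\end{proof}

In particular, for minimal systems of a given size, the conjugacy classes of $x$ and $yx$ determine all the exponents.

\begin{theorem}\label{T:cover}
There is a regular Galois extension $E/\Q(T)$ with group $G$, one of whose inertia groups contains a special element.
\end{theorem}

For odd $\ell$ we use hypergeometric triples, whose rigidity is due to Levelt and Belyi (see \cite{BH,Belyi}, and \cite[Chapter II]{MM} for realizations of linear groups by such triples). For $\ell=2$ we enlarge a rigid triple in $\GL_3(2)$, by an operation akin to Katz's middle convolution as developed by Dettweiler and Reiter \cite{DR}. What matters for us is the control over Jordan blocks.

\begin{proof}[Proof for odd $\ell$]
We choose a multiset $A$ of $n$ roots of unity in $\overline{\F}_\ell$ and an odd quadratic Dirichlet character $\chi$ with $\chi(\ell)=1$. Write $\zeta_N$ for a root of unity of order $N$ and, if $\ell\neq 3$, put $\omega=\zeta_3$. In each case the elements listed are completed to $n$ elements by copies of $1$.
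\begin{enumerate}
\item[(a)] If $\ell\equiv1\pmod 3$, take $\omega,\omega,-\omega^2,-\omega^2$, with $\chi$ of conductor $3$.
\item[(b)] If not, and $\ell\equiv3\pmod 8$, take $\zeta_8,\zeta_8,\zeta_8^3,\zeta_8^3$, with $\chi$ of conductor $8$.
\item[(c)] Otherwise $\ell\equiv5\pmod{12}$ or $\ell\equiv23\pmod{24}$. In the first case let $N=4$. In the second let $N\equiv3\pmod4$ be a prime dividing $4\ell-1$, and note that $N\neq3$. Let $\chi$ have conductor $N$, and take $\omega,\omega,\omega^2,\omega^2$ together with the set $O=\{\zeta_N^a:\chi(a)=1\}$.
\end{enumerate}
In (c) we have $|O|=1$ or $|O|\leq2\ell-1$ respectively, so $n\geq 4+|O|$ as required.

In all cases $A^\ell=A$, the multisets $A$ and $-A$ are disjoint, and $A^m=A^{\chi(m)}$ for $m$ prime to $|G|$. Moreover, $A^{-1}\neq\lambda A$ for every scalar $\lambda$. Indeed, suppose that equality holds. In (a) and (b), the only element of odd multiplicity is $1$, so $\lambda=1$; but $A^{-1}\neq A$. In (c), the elements of multiplicity two form the set $\{\omega,\omega^2\}$ or $\{1,\omega,\omega^2\}$, so $\lambda^3=1$. Then $\lambda O=O^{-1}$, whence $\lambda^N=1$ and $\lambda=1$; but $O^{-1}\neq O$.

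Apply Lemma~\ref{L:kalman} with $c=1$ to
\[
R(z)=\prod_{\alpha\in A}\frac{z+\alpha}{z-\alpha}\in\F_\ell(z).
\]
We obtain a minimal system on $V$ in which $x$ has eigenvalues $A$, with one Jordan block for each distinct eigenvalue, and $yx$ is conjugate to $-x$. The unipotent part of $x$ is special. Since $1+QP=R(0)=-1$, the element $y$ is conjugate to $\diag(-1,1,\dots,1)$. A subspace stable under $y$ either contains $\im P$ or lies in $\ker Q$, so minimality shows that $\langle x,y\rangle$ is irreducible.

Write $g\mapsto\bar g$ for the projection $\GL_n(\ell)\to G$, which multiplies each element by a scalar. By Lemma~\ref{L:gen}, $\bar x$ and $\bar y$ generate $G$. Let $C$ be the class of $\bar x$. In the triple $(\bar y,\bar x,(\bar y\bar x)^{-1})$, the first entry is an involution and the others lie in $C$ and $C^{-1}$. As $C^m=C^{\chi(m)}$, the triple is rational.

Any other generating triple with product $1$ in these classes yields, after rescaling, an irreducible pair $x',y'$ such that $x'$, $y'$, $y'x'$ are conjugate to $x$, $y$, $yx$ respectively. Writing $y'=1+P'Q'$ gives a minimal system of size $1$. Its transfer function has the same exponents as $R$ and takes the value $1$ at infinity, so it equals $R$. By Lemma~\ref{L:kalman}, the two pairs are conjugate. Thus the triple is rigid and Theorem~\ref{T:rigid} applies. The unipotent part of $x$ is a power of $\bar x$, which completes the proof.
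\end{proof}

\begin{proof}[Proof for $\ell=2$]
Let $D_1,D_2$ be the two classes of elements of order $7$ in $\GL_3(2)$. By the character table, the number of pairs $(v_1,v_2)\in D_1\times D_2$ with $v_1v_2$ of order $3$ is
\[
\frac{24\cdot24\cdot56}{168}\Bigl(1-\frac18\Bigr)=168.
\]
Each such pair generates $\GL_3(2)$, since a proper subgroup of order divisible by $7$ has a normal Sylow $7$-subgroup. Hence all these pairs are conjugate. Fix one of them.

For a system of size $6$, split $P$ and $Q$ into blocks $P_i:\F_2^3\to U$ and $Q_i:U\to\F_2^3$, where $i=1,2$. Let $B_2=1+Q_2P_2$ be the lower right block of $R(0)$. If it is invertible, put
\[
y_2=1+P_2Q_2,\qquad y_1=1+P_1Q_1y_2^{-1},\qquad B_1=1+Q_1y_2^{-1}P_1.
\]
Then $y=y_1y_2$ and $y_iP_i=P_iB_i$, and $B_1$ is the Schur complement of $B_2$ in $R(0)$. Call the system \emph{good} if $B_i\in D_i$ for both $i$. This condition depends only on $R(0)$.

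In a good system $B_i-1$ is invertible, so $P_i$ is injective and $y_i$ is conjugate to $v_i\oplus1$. Conversely, any $x,y_1,y_2$ with $y_i$ conjugate to $v_i\oplus 1$ come from a good system. This system is unique up to the changes of basis $(P_i,Q_i)\mapsto(P_ih_i^{-1},h_iQ_i)$, which conjugate $R$ by $\diag(h_1,h_2)$. It is minimal if $\langle x,y_1,y_2\rangle$ is irreducible.

Start from the good minimal system with $U=\F_2^3$, $x=1$, $y_i=v_i$ and $P_i=1$, and let $R_0$ be its transfer matrix. All four blocks of $R_0(0)-1$ are invertible. Write $\Phi_m$ for the cyclotomic polynomials, and recall that $\Phi_3,\Phi_5,\Phi_9$ are irreducible over $\F_2$. The exponents of $R_0$ are $(-1,-1,-1,0,0,1)$ at $\Phi_1$ and $(0,0,0,0,0,1)$ at $\Phi_3$, and they vanish elsewhere.

Write $n=12j+1$, so that $j\geq3$. Choose $a,b\geq0$ with $4a+6b=2j$, and put
\[
\rho=\Phi_5^a\Phi_9^b/\Phi_3^j,\qquad R=\rho R_0.
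\]
Since $\rho(0)=\rho(\infty)=1$, the minimal system with transfer matrix $R$ is good. By Lemma~\ref{L:kalman}, the elementary divisors are
\begin{align*}
\text{for }x:&\quad \Phi_1\ (3\text{ times}),\quad \Phi_3^j\ (5\text{ times}),\quad \Phi_3^{j-1};\\
\text{for }yx:&\quad \Phi_1,\quad \Phi_5^a\ (6\text{ times}),\quad \Phi_9^b\ (6\text{ times}).
\end{align*}
The underlying space therefore has dimension $12j+1$, and we identify it with $V$.

Some power of $x$ is special. To see this, choose $j'\in\{j-1,j\}$ which is not a power of $2$, and a power $w$ of $2$ with $2w<j'<4w$. The unipotent part $u_0$ of $x$ has at least two Jordan blocks of size $j'$. Under $u_0^w$, each of them splits into $w$ blocks whose sizes differ by at most one, so one of these has size $3$.

Next let $W\subset V$ be stable under $x,y_1,y_2$. Since $y_i$ acts irreducibly on $\im P_i$, for each $i$ we have $\im P_i\subset W$ or $Q_iW=0$. If the first holds for both $i$, then $W=V$ by minimality. If the second holds for both, then $W=0$. In any other case some block $Q_{i'}P_i$ of $R(0)-1=R_0(0)-1$ vanishes, which is false. So $\langle x,y_1,y_2\rangle$ is irreducible. The element $y_1$ satisfies (ii) and (iii) of Lemma~\ref{L:gen}, because $n\geq37$. Hence $x,y_1,y_2$ generate $G$.

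Consider the tuple $(y_1,y_2,x,(yx)^{-1})$. Raising to a power prime to $|G|$ fixes or interchanges the first two classes and fixes the last two, so the tuple is rational.

Another generating tuple with product $1$ in the same classes gives a good minimal system, whose transfer matrix $R'$ has the same exponents as $R$. Then $R'/\rho$ has the same exponents as $R_0$, and its minimal system is good. That system thus has dimension $3$, with $x=1$, with $y_i\in D_i$, and with $y_1y_2$ of order $3$. Since all such pairs are conjugate, $R'/\rho$ is conjugate to $R_0$ by a constant matrix $\diag(h_1,h_2)$. After a change of basis we therefore have $R'=R$, and Lemma~\ref{L:kalman} shows that the two tuples are conjugate. So the tuple is rigid, and Theorem~\ref{T:rigid} applies.
\end{proof}

After a fractional linear change of $T$, we may assume that the special element $u$ of Theorem~\ref{T:cover} lies in an inertia group above a finite point $\beta$. Choose a generator $\theta$ of $E/\Q(T)$ whose minimal polynomial $F(T,Y)$ lies in $\Z[T,Y]$ and is monic in $Y$. Let $\Delta(T)$ be its discriminant. The following is a variant of results of Beckmann \cite{Beckmann} and K\"onig, Legrand and Neftin \cite{KLN}.

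\begin{lemma}\label{L:spec}
There are an integer $s\geq1$, a set $\mathcal P$ of primes of positive density, and residue classes $c_p \pmod{p^{s+1}}$ for $p\in\mathcal P$, with the following property. If $\tau\in\Z$ and $F(\tau,Y)$ is irreducible, then $L_\tau=\Q[Y]/(F(\tau,Y))$ is Galois with group $G$. If also $\tau\equiv c_p\pmod{p^{s+1}}$, then some prime of $L_\tau$ above $p$ has decomposition and inertia group both equal to $\langle u\rangle$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the $G$-stable ring generated over $\Q[T]$ by the conjugates of $\theta$, so that $\mathcal R[1/\Delta]=\Q[T,1/\Delta][\theta]$. If $F(\tau,Y)$ is irreducible, then $\Delta(\tau)\neq0$. Hence $\mathcal R/(T-\tau)=L_\tau$, and $G$ acts faithfully on this field of degree $|G|$.

Let $e$ be the order of the inertia group containing $u$, and let $s$ be the index of $\langle u\rangle$ in it. Embed $\mathcal R$ in $\overline\Q[[S]]$ with $T=\beta+S^e$, so that $S\mapsto\zeta_eS$ induces a generator $g$ of this inertia group. Then $\langle g^s\rangle=\langle u\rangle$. By Eisenstein's theorem, the conjugates of $\theta$ have coefficients in a number field $k_0$, integral away from finitely many primes. We may assume that $\beta,\zeta_e\in k_0$. Let $\mathcal P$ consist of the primes that split completely in $k_0$, omitting those that divide $e$ and those at which $\beta$ or these coefficients fail to be integral.

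For $p\in\mathcal P$, embed $k_0$ in $\Q_p$ and put $c_p=\beta+p^s$. If $\tau\equiv c_p\pmod{p^{s+1}}$, then $\tau-\beta=p^sw^e$ for some $w\in1+p\Z_p$. Let $\varpi^{e/s}=p$. Evaluation at $S=w\varpi$ sends $T$ to $\tau$, and so defines an embedding $L_\tau\to\Q_p(\varpi)$. The extension $\Q_p(\varpi)/\Q_p$ is cyclic and totally ramified of degree $e/s$. Its generator $\varpi\mapsto\zeta_e^s\varpi$ acts on $L_\tau$ as $g^s$, which has order $e/s$. The lemma follows.
\end{proof}

\section{The genus theory of permutation modules}

Let $\Gamma$ be a finite group acting transitively on a set $\Omega$. Let $M$ be the module of functions $\Omega\to\F_\ell$, and let $M'$ be a submodule. We call $\gamma\in\Gamma$ \emph{impure} for $M'$ if
\[
(\gamma-1)M\cap M'\neq(\gamma-1)M'.
\]
This property depends only on the conjugacy class of $\langle\gamma\rangle$. Note that a function lies in $(\gamma-1)M$ exactly when its sum over every orbit of $\langle\gamma\rangle$ is zero.

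Classical genus theory corresponds to taking for $M'$ the constant functions, for which $\gamma$ is impure when all its cycles have length divisible by $\ell$. To treat general $M'$ we compare a Selmer group with its dual, an idea going back to Cassels \cite{Cassels}.

\begin{theorem}\label{T:genus}
Let $L/\Q$ be Galois with group $\Gamma$, and let $K$ be the fixed field of the stabilizer of a point of $\Omega$. Suppose that there are $t$ primes $p$ above which the decomposition and inertia groups coincide and are generated by an element impure for $M'$. Then
\[
\rk_\ell\Cl(K)\geq t-2[K:\Q].
\]
\end{theorem}

\begin{proof}
Let $p$ be one of the $t$ primes, with decomposition group $\langle\gamma\rangle$. Choose $\psi\in M$ such that $(\gamma-1)\psi$ lies in $M'$ but not in $(\gamma-1)M'$. The cocycle $\sigma\mapsto\sigma\psi-\psi$ defines a nonzero class in $H^1(\langle\gamma\rangle,M')$ which dies in $H^1(\langle\gamma\rangle,M)$. Inflate it to a class $\xi_p\in H^1(\Q_p,M')$. The inertia group maps onto $\langle\gamma\rangle$ and inflation is injective, so $\xi_p$ is ramified.

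Define local conditions $\mathcal L_v\subset H^1(\Q_v,M')$ as follows. At each of the $t$ primes, let $\mathcal L_p$ be spanned by $\xi_p$ and the unramified classes. At every other prime, including $\ell$, take the unramified classes. At infinity take $0$. Let $H^1_{\mathcal L}\subset H^1(\Q,M')$ be the resulting Selmer group.

Let $M'^*$ be the Cartier dual of $M'$, and $H^1_{\mathcal L^\perp}$ the dual Selmer group. The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} states that
\[
\frac{\#H^1_{\mathcal L}}{\#H^1_{\mathcal L^\perp}}
=\frac{\#H^0(\Q,M')}{\#H^0(\Q,M'^*)}\prod_{v}\frac{\#\mathcal L_v}{\#H^0(\Q_v,M')}.
\]
At a finite place the unramified classes number $\#H^0(\Q_v,M')$. So each of the $t$ primes contributes a factor $\ell$, and every other prime contributes $1$. It follows that $\dim H^1_{\mathcal L}\geq t-2\dim M'$.

The kernel of $H^1(\Q,M')\to H^1(\Q,M)$ is a quotient of $H^0(\Q,M/M')$. The image of $H^1_{\mathcal L}$ in $H^1(\Q,M)$ therefore has dimension at least
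\[
t-2\dim M'-\dim(M/M')\geq t-2[K:\Q].
\]
Since each $\xi_p$ dies in $H^1(\Q_p,M)$, the classes in this image are unramified at every prime and trivial at infinity.

Shapiro's lemma identifies $H^1(\Q,M)$ with $H^1(K,\F_\ell)$, by restriction to $K$ followed by evaluation at the chosen point of $\Omega$. Our classes thus become characters of the absolute Galois group of $K$ that are unramified at all places. By class field theory they are characters of $\Cl(K)$.
\end{proof}

We now take $\Gamma=G$ and $\Omega=\PP(V)$. For odd $\ell$, let $M'$ be the space of homogeneous polynomials of degree $\ell-1$ on $V$. These define functions on $\PP(V)$, and distinct polynomials give distinct functions. For $\ell=2$ we have $\PP(V)=V\setminus\{0\}$, and we let $M'$ be spanned by the squarefree monomials of degree $1$ and $2$. In both cases $M'$ is $G$-stable. (These modules are Reed--Muller codes. All submodules of $M$ were determined by Bardoe and Sin \cite{BardoeSin}.)

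\begin{lemma}\label{L:impure}
Every special element $u\in G$ is impure for $M'$.
\end{lemma}

\begin{proof}
Choose coordinates adapted to a Jordan decomposition of $V$. We may label those of the two distinguished blocks as $a_i$ and $b_i$, in such a way that $u$ fixes $a_1$ and $b_1$ and acts by $a_i\mapsto a_i+a_{i-1}$ and $b_i\mapsto b_i+b_{i-1}$ for $i>1$. It suffices to find $f\in M'$ whose orbit sums vanish, and a $u$-invariant linear form $\lambda$ on $M'$ with $\lambda(f)\neq0$.

Suppose that $\ell$ is odd. Put $h=(\ell-1)/2$ and
\[
q=a_1b_2-a_2b_1,\qquad f=q^h,\qquad
\nabla=\frac{\partial^2}{\partial a_1\partial b_2}-\frac{\partial^2}{\partial a_2\partial b_1}.
\]
Both $q$ and $\nabla$ are invariant under $u$. In particular $f$ is constant on orbits, so it sums to zero on each orbit of length divisible by $\ell$. Every other orbit is a fixed point, where $a_1=b_1=0$ and hence $f=0$. Take $\lambda=\nabla^h$. Since $\nabla q^i=i(i+1)q^{i-1}$, we have $\lambda(f)=h!\,(h+1)!$, which is nonzero in $\F_\ell$.

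Suppose that $\ell=2$, and put $f=a_1b_3$. The function $a_1$ is constant on orbits, and $f$ vanishes where $a_1=0$. An orbit on which $a_1=1$ has length divisible by $4$, because $u^2a_3=a_3+a_1$. The sum of $f$ over such an orbit is zero, because $(1+u+u^2+u^3)b_3=(u-1)^3b_3=0$.

Let $\lambda$ be the sum of the coefficients of $a_1b_3$, $a_2b_2$, $a_3b_1$ and $a_2b_3$, so that $\lambda(f)=1$. The span of the nine monomials $a_ib_j$ is $u$-stable, and so is the span of the remaining monomials. We compute
\begin{align*}
(u-1)(a_2b_3)&=a_1b_3+a_2b_2+a_1b_2,\\
(u-1)(a_3b_2)&=a_3b_1+a_2b_2+a_2b_1,\\
(u-1)(a_3b_3)&=a_3b_2+a_2b_3+a_2b_2,
\end{align*}
while the images of the other six $a_ib_j$ involve only $a_1b_1$, $a_1b_2$ and $a_2b_1$. So $\lambda$ vanishes on $(u-1)M'$.
\end{proof}

\begin{remark}\label{R:limit}
There are no impure elements when $M$ is semisimple. By the classification of transitive groups of prime degree and the results of Mortimer \cite{Mortimer}, a group of prime degree $d\neq\ell$ has semisimple $M$ unless $(\ell,d)$ is $(3,11)$ or $(2,23)$, or $d$ is the number of points of a projective space over a field of characteristic $\ell$. This accounts for the shape of the degrees in our theorems.
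\end{remark}

\section{Proofs of Theorems~\ref{T:1},~\ref{T:2},~\ref{T:3},~\ref{T:4}}

We keep the notation of Lemma~\ref{L:spec}. By Hilbert's irreducibility theorem, in the form proved by Schinzel \cite{Schinzel}, there is an arithmetic progression $\tau_0+m_0\Z$ on which $F(\tau,Y)$ is irreducible. For $\tau$ in this progression, let $K_\tau\subset L_\tau$ be the fixed field of the stabilizer of a point of $\PP(V)$. It has degree $d$ and Galois closure $L_\tau$.

\begin{proof}[Proof of Theorems~\ref{T:1} and~\ref{T:2}]
Given $t$, let $p_1,\dots,p_t$ be the first $t$ primes of $\mathcal P$ not dividing $m_0$. The congruences
\begin{equation}\label{eq:cong}
\tau\equiv\tau_0\pmod{m_0},\qquad \tau\equiv c_{p_i}\pmod{p_i^{s+1}}\quad(1\leq i\leq t)
\end{equation}
define a residue class modulo $m_t=m_0(p_1\cdots p_t)^{s+1}$. For $\tau$ in this class, Lemma~\ref{L:spec} shows that each $p_i$ has decomposition and inertia group $\langle u\rangle$ in $L_\tau$, up to conjugacy. By Lemma~\ref{L:impure} and Theorem~\ref{T:genus},
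\begin{equation}\label{eq:rank}
\rk_\ell\Cl(K_\tau)\geq t-2d.
\end{equation}
Since $t$ is arbitrary, both theorems follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:3}]
For positive $\tau$ in our progression we have
\begin{equation}\label{eq:disc}
|\Disc(K_\tau)|\leq|\Disc(L_\tau)|\leq|\Delta(\tau)|\ll\tau^{\deg\Delta}.
\end{equation}
As $\mathcal P$ has positive density, $\log m_t\ll t\log t$. Taking the solution of \eqref{eq:cong} with $1\leq\tau\leq m_t$ gives $\log|\Disc(K_\tau)|\ll t\log t$. Together with \eqref{eq:rank}, this proves the first assertion on letting $t\to\infty$.

For the second, fix $t=r+2d$ and a solution $\tau_1\geq0$ of \eqref{eq:cong}. Since $E$ is regular, $F(\tau_1+m_tT,Y)$ is absolutely irreducible. A theorem of Dvornicich and Zannier \cite{DZ} (see also \cite[Section 3]{BG}) states that the specializations of such a polynomial at $T=1,\dots,B$ generate $\gg B/\log B$ distinct fields. Distinct fields $L_\tau$ give non-isomorphic fields $K_\tau$. By \eqref{eq:rank} and \eqref{eq:disc}, we may therefore take any positive $\delta<1/\deg\Delta$.
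\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:4}]
Let $\tau$ satisfy \eqref{eq:cong}, with $t$ so large that some $p_i$ is unramified in $k$. The intersection of $L_\tau$ with the Galois closure of $k$ is then a proper Galois subextension of $L_\tau$. It equals $\Q$, because $G$ is simple. Hence $[K_\tau k:k]=d$.

Let $K'$ be any extension of $K_\tau k$ of degree $d'/d$. By class field theory, the cokernel of the norm map $\Cl(K')\to\Cl(K_\tau)$ has order at most $[K':K_\tau]=[k:\Q]d'/d$. Consequently
\[
\rk_\ell\Cl(K')\geq t-2d-\log_\ell\bigl([k:\Q]d'/d\bigr),
\]
and the right side tends to infinity with $t$.
\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{Asch} M. Aschbacher, On the maximal subgroups of the finite classical groups, \emph{Invent. Math.} 76 (1984), 469--514.

\bibitem{BardoeSin} M. Bardoe and P. Sin, The permutation modules for $\GL(n+1,\F_q)$ acting on $\PP^n(\F_q)$ and $\F_q^{n+1}$, \emph{J. London Math. Soc.} 61 (2000), 58--80.

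\bibitem{Beckmann} S. Beckmann, On extensions of number fields obtained by specializing branched coverings, \emph{J. Reine Angew. Math.} 419 (1991), 27--53.

\bibitem{Belyi} G. V. Belyi, On Galois extensions of a maximal cyclotomic field, \emph{Math. USSR Izv.} 14 (1980), 247--256.

\bibitem{BH} F. Beukers and G. Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, \emph{Invent. Math.} 95 (1989), 325--354.

\bibitem{BG} Yu. Bilu and J. Gillibert, Chevalley--Weil theorem and subgroups of class groups, \emph{Israel J. Math.} 226 (2018), 927--956.

\bibitem{BHR} J. N. Bray, D. F. Holt and C. M. Roney-Dougal, \emph{The Maximal Subgroups of the Low-Dimensional Finite Classical Groups}, Cambridge University Press, 2013.

\bibitem{Brumer} A. Brumer, Ramification and class towers of number fields, \emph{Michigan Math. J.} 12 (1965), 129--131.

\bibitem{BS} A. Brumer and J. H. Silverman, The number of elliptic curves over $\Q$ with conductor $N$, \emph{Manuscripta Math.} 91 (1996), 95--102.

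\bibitem{Cassels} J. W. S. Cassels, Arithmetic on curves of genus 1, VIII, \emph{J. Reine Angew. Math.} 217 (1965), 180--199.

\bibitem{DR} M. Dettweiler and S. Reiter, An algorithm of Katz and its application to the inverse Galois problem, \emph{J. Symbolic Comput.} 30 (2000), 761--798.

\bibitem{DZ} R. Dvornicich and U. Zannier, Fields containing values of algebraic functions, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 21 (1994), 421--443.

\bibitem{GL1} J. Gillibert and A. Levin, A geometric approach to large class groups: a survey, arXiv:1803.05800.

\bibitem{GL2} J. Gillibert and A. Levin, Elliptic surfaces over $\PP^1$ and large class groups of number fields, arXiv:1811.08166.

\bibitem{GS} R. M. Guralnick and J. Saxl, Generation of finite almost simple groups by conjugates, \emph{J. Algebra} 268 (2003), 519--571.

\bibitem{KFA} R. E. Kalman, P. L. Falb and M. A. Arbib, \emph{Topics in Mathematical System Theory}, McGraw-Hill, 1969.

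\bibitem{KLN} J. K\"onig, F. Legrand and D. Neftin, On the local behavior of specializations of function field extensions, \emph{Int. Math. Res. Not.} (2019), 2951--2980.

\bibitem{Levin} A. Levin, Ideal class groups, Hilbert's irreducibility theorem, and integral points of bounded degree on curves, \emph{J. Th\'eor. Nombres Bordeaux} 19 (2007), 485--499.

\bibitem{MM} G. Malle and B. H. Matzat, \emph{Inverse Galois Theory}, Springer, 1999.

\bibitem{Mortimer} B. Mortimer, The modular permutation representations of the known doubly transitive groups, \emph{Proc. London Math. Soc.} 41 (1980), 1--20.

\bibitem{Nakano} S. Nakano, On ideal class groups of algebraic number fields, \emph{J. Reine Angew. Math.} 358 (1985), 61--75.

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.

\bibitem{Schinzel} A. Schinzel, On Hilbert's irreducibility theorem, \emph{Ann. Polon. Math.} 16 (1965), 333--340.

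\bibitem{Serre} J.-P. Serre, \emph{Topics in Galois Theory}, Jones and Bartlett, 1992.

\bibitem{Volklein} H. V\"olklein, \emph{Groups as Galois Groups}, Cambridge University Press, 1996.

\end{thebibliography}

\end{document}
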